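\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frl}{\mathfrak{l}}
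\newcommand{\dG}{G^{\vee}}
\newcommand{\dg}{\mathfrak{g}^{\vee}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\uC}{\underline{\CC}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\sing}{sing}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\ev}{\mathrm{ev}}

\title{Betti Geometric Langlands for three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a semisimple group of adjoint type. When a curve acquires nodes, nearby cycles give a functor from nilpotent sheaves on $\Bun_G$ of the curve to nilpotent sheaves on $\Bun_G$ of the normalization. We compute its Langlands dual when the normalization is connected of genus at least three. This extends the Betti Geometric Langlands correspondence to three-dimensional cobordisms between such surfaces. We then attach to every closed oriented three-manifold $M$ a complex of ``automorphic forms'', defined using sheaves on $\Bun_G$ of a Heegaard surface. We prove that it depends only on $M$, and is isomorphic to the complex of volume forms on the derived stack of dual group local systems on $M$.
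\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation: Langlands duality in dimension three}

Let $G$ be a complex semisimple group of adjoint type, $d$ its dimension, and $\dG$ its dual group, which is simply connected. All sheaves have complex coefficients. For a finite CW complex $T$, write $\Loc(T)$ for the derived stack of $\dG$-local systems on $T$.

A connected smooth projective curve $X$ has an automorphic category and a spectral category
\[
\cA(X)=\Sh_{\cN}(\Bun_G(X)),\qquad \cB(X)=\IndCoh_{\cN}(\Loc(X)).
\]
Nadler and Yun \cite{NY} constructed an action of $\Perf(\Loc(X))$ on $\cA(X)$. The Betti Geometric Langlands correspondence, conjectured in \cite{BN} and proved in \cite{GLC}, is an equivalence of module categories
\[
\LL_X:\cA(X)\xrightarrow{\ \sim\ }\cB(X).
\]

The Betti conjecture was designed to be the value on surfaces of the Kapustin--Witten duality between four-dimensional topological field theories \cite{KW}. The duality should therefore also identify functors attached to three-dimensional cobordisms, and vector spaces attached to closed three-manifolds. In the analogy between three-manifolds and global fields, these vector spaces are the spaces of automorphic forms; see \cite{BZSV}.

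The spectral half of this prediction is easy to write down. To a closed three-manifold $M$ it assigns the global sections $\RG(\Loc(M),\omega)$ of the dualizing sheaf. The same expression appears in the description of unramified automorphic functions over a function field \cite{GR}. The automorphic half is less evident, because $\cA(X)$ is made out of holomorphic bundles. In this paper we construct the automorphic half and prove the duality. There are three main results.

\subsection{Pinching a curve}\label{ss:intro pinch}

Let $\pi:\cX\to S$ be a flat projective family of connected curves over a smooth algebraic curve. Assume that the fibers are smooth, except for one irreducible fiber $X_0$ with $k$ nodes. Let $X$ be a nearby fiber, $X'$ the normalization of $X_0$, and
\[
q:\Bun_G(X_0)\to\Bun_G(X')
\]
the pullback of bundles. By a theorem of F\ae rgeman and Kj\ae rsgaard \cite{FK}, an object $\cF\in\cA(X)$ spreads out uniquely to the neighboring smooth fibers. It thus has nearby cycles $\psi\cF$ on $\Bun_G(X_0)$. We set
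\begin{equation}\label{eq:Psi}
\Psi(\cF)=q_*\psi\cF[-kd].
\end{equation}
On the spectral side, the collapse $X\to X_0$ and the normalization $X'\to X_0$ give a correspondence
\begin{equation}\label{eq:corr}
\Loc(X)\xleftarrow{\ i\ }\Loc(X_0)\xrightarrow{\ p\ }\Loc(X').
\end{equation}

\begin{theorem}[Duality for nodal degenerations]\label{th:nodal}
The functor $\Psi$ takes $\cA(X)$ to $\cA(X')$. If $X'$ has genus at least three, then
\[
\LL_{X'}\circ\Psi\simeq p_*i^!\circ\LL_X .
\]
\end{theorem}

The proof computes the nearby cycles of only one object, the constant sheaf. Artin vanishing bounds the perverse amplitude of $\Psi$ by $kd$, which is also the codimension of $\Loc(X_0)$. This coincidence forces the spectral kernel of the left adjoint of $\Psi$ to be a Cohen--Macaulay sheaf on $\Loc(X_0)$. The constant sheaf shows that the kernel has rank one, and we finish by proving that representation varieties of surface groups are factorial.

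\subsection{Cobordisms}\label{ss:intro cob}

Call a closed oriented surface {\em admissible} if it is connected, has genus at least three, and is equipped with a complex structure. A connected oriented cobordism $M$ from one admissible surface $X$ to another $X'$ can be cut along admissible surfaces into pieces, each consisting only of $1$-handles or only of $2$-handles.

Attaching $2$-handles has the same effect on a surface as pinching and normalizing. To such a piece we assign the functor $\Psi$, preceded and followed by parallel transport over the moduli of curves. To a piece with $k$ $1$-handles we assign the left adjoint of the functor of the reversed piece, shifted by $[kd]$. Composing, we obtain a functor
\[
\cA(M):\cA(X)\to\cA(X').
\]
The dual group plays no role in this definition; the details are in Section~\ref{ss:cob}.

\begin{theorem}[Duality for cobordisms]\label{th:cob}
Let $s:\Loc(M)\to\Loc(X)$ and $t:\Loc(M)\to\Loc(X')$ be the restriction maps. Then
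\[
\LL_{X'}\circ\cA(M)\simeq t_*s^!\circ\LL_X .
\]
In particular, up to isomorphism, $\cA(M)$ is independent of all choices, and gluing of cobordisms corresponds to composition of functors.
\end{theorem}

\subsection{Closed three-manifolds}\label{ss:intro closed}

Suppose now that $X$ has genus $g\ge3$ and that $X_0$ has $g$ nodes. The vanishing cycles are then the meridians of a handlebody $H$ bounded by $X$. The bundles on $X_0$ that become trivial on $X'=\PP^1$ form an open substack $G^g/G$ of $\Bun_G(X_0)$. We define $\cS_H\in\cA(X)$ by
\begin{equation}\label{eq:SH}
\RHom(\cS_H,\cF)=\RG(G^g/G,\psi\cF)[-2(g-1)d].
\end{equation}
Parallel transport defines $\cS_H$ for any handlebody bounded by an admissible surface. Any compact connected oriented three-manifold $M$ with admissible boundary is the union of such a handlebody $H$ and a cobordism $C$ made of $2$-handles. We put $\cS_M=\cA(C)\cS_H$.

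Every closed connected oriented three-manifold has a Heegaard splitting $M=H_1\cup_XH_2$ of some genus $g\geq 3$. Choose a complex structure on $X$, and define the {\em complex of automorphic forms} of $M$ to be
\[
\cA(M)=\RHom_{\cA(X)}(\cS_{H_2},\cS_{H_1})[(g-1)d].
\]

\begin{theorem}[Langlands correspondence for three-manifolds]\label{th:closed}
Let $M$ be a compact connected oriented three-manifold.
\begin{enumerate}
\item If $\partial M$ is admissible, then $\LL_{\partial M}(\cS_M)$ is the projection to $\cB(\partial M)$ of the direct image of $\omega_{\Loc(M)}$.
\item If $M$ is closed, there is an isomorphism
\[
\cA(M)\simeq\RG(\Loc(M),\omega_{\Loc(M)}),
\]
under which the excursion operators $\cO(\Loc(X))$ of the Heegaard surface act by restriction to $\Loc(M)$.
\end{enumerate}
In particular, up to isomorphism, $\cS_M$ and $\cA(M)$ are independent of all choices.
\end{theorem}

For example, $\cA(S^3)\simeq\mathrm{Sym}(\dg[-2])^{\dG}\simeq H^*(BG)$. A variant of the construction recovers the coordinate ring of $\Hom(\pi_1(M),\dG)$ as a Whittaker coefficient; see Corollary~\ref{cor:framed}.

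\begin{remark}
The closest earlier work is the automorphic gluing functor of Nadler and Yun \cite{NYglue}, which is built from nearby cycles of nilpotent sheaves in a nodal degeneration. Their functor involves level structures at the nodes, and $\Psi$ is an unramified relative of their construction. We rely on their universal nilpotent cone \cite{NYcone}, on \cite{FK} and \cite{GLC}, and on the exactness theorems of F\ae rgeman and Raskin \cite{FR}. These inputs are stated in Theorems~\ref{th:input} and~\ref{th:family}.

Defining a field theory on connected surfaces handle by handle follows Wehrheim and Woodward \cite{WW}. Deducing the Cohen--Macaulay property from an equality of amplitude and codimension is familiar from modularity lifting \cite{CG}. Branes in the Hitchin system attached to three-manifolds were considered in \cite{BS}. The duality for skein modules discussed in \cite{J} concerns a generic value of the Kapustin--Witten parameter, and is a different statement from ours.
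\end{remark}

\begin{remark}
Theorem~\ref{th:closed}(2) places no restriction on the closed manifold. We do not treat groups that are not adjoint, disconnected level surfaces, or boundaries of genus less than three, such as those of knot complements. We also make no claim of higher coherence for the isomorphisms above.
\end{remark}

\section{Notation and first properties}

\subsection{Spectral side}

Let $X$ be a closed connected oriented surface with a base point $x$, and put $Y=\Loc(X)$. Singular support on $Y$ is understood as in \cite{AG}. Over a local system $\sigma$ it lies in $H^0(X,(\dg)^*_\sigma)$. The compact objects of $\cB(X)$ are the coherent complexes with nilpotent singular support, and they generate. For $V\in\Rep(\dG)$, the base point gives a vector bundle $V\otimes\cO_Y$ with an action of $\pi_1(X,x)$.

Let $\bu:\IndCoh(Y)\to\QCoh(Y)$ be the standard functor. Its left adjoint $\Xi$ is fully faithful and lands in $\cB(X)$. Let $\br:\IndCoh(Y)\to\cB(X)$ be the right adjoint of the inclusion; this is the projection in Theorem~\ref{th:closed}. These functors are $\Perf(Y)$-linear, and $\bu\br\simeq\bu$. Since $\bu$ is $t$-exact and is an equivalence on bounded below objects,
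\begin{equation}\label{eq:bdd}
\RHom(\cM,\cM')\simeq\RHom(\bu\cM,\bu\cM')\quad\text{whenever $\cM'$ is bounded below.}
\end{equation}

\subsection{Automorphic side}

The category $\cA(X)$ consists of all complexes on $\Bun_G(X)$ whose singular support is made of nilpotent Higgs fields. Its objects are weakly constructible. It is closed under limits and colimits and carries the perverse $t$-structure \cite[Ch.~X]{KS}. We apply results of \cite{KS} in charts of finite type. There our functors have finite amplitude, so those results extend to unbounded complexes by truncation.

For $V\in\Rep(\dG)$, let $\IC_V$ be the corresponding perverse sheaf on the affine Grassmannian $\Gr$, and let $H_V:\Sh(\Bun_G(X))\to\Sh(\Bun_G(X)\times X)$ be the Hecke functor. Write $H_{V,x}$ for its restriction to $x$.

\begin{theorem}\label{th:input}
The following statements are known.
\begin{enumerate}
\item \textup{(\cite{NY})} For $\cF\in\cA(X)$, the complex $H_V\cF$ is locally constant along $X$, with fibers in $\cA(X)$. There is an action of $\Perf(Y)$ on $\cA(X)$ in which $V\otimes\cO_Y$ acts by $H_{V,x}$, compatibly with monodromy.
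\item \textup{(\cite{GLC})} There is a $\Perf(Y)$-linear equivalence $\LL_X:\cA(X)\to\cB(X)$ such that $W_X=\LL_X^{-1}(\cO_Y)$ corepresents a shift of the Whittaker functional.
\item \textup{(\cite{FR})} The shift can be chosen so that $\RHom(H_{V,x}W_X,\cF)$ lies in degree zero for every $V$ and every constructible perverse sheaf $\cF\in\cA(X)$.
\end{enumerate}
\end{theorem}

We fix this shift, and often omit the subscript from $\LL_X$. We will need part (3) without the constructibility assumption.

\begin{lemma}\label{l:exact}
The functors $\RHom(H_{V,x}W_X,-)$ are $t$-exact on $\cA(X)$. Hence $H_{V,x}W_X\in\cA(X)^{\le0}$, and $\bu\LL:\cA(X)\to\QCoh(Y)$ is $t$-exact.
\end{lemma}

\begin{proof}
Consider the microstalks at general points $\xi$ of the components of the nilpotent cone, in all charts of an atlas. They are $t$-exact, jointly conservative, and preserve limits and colimits. So they are corepresented by compact generators $P_\xi\in\cA(X)^{\le0}$. The compact object $C=H_{V,x}W_X$ lies in the thick subcategory generated by a finite sum $P$ of these. The algebra $A=\RHom(P,P)$ is connective, the $A$-module $N=\RHom(C,P)$ is perfect, and
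\[
\RHom(C,\cF)\simeq\RHom(P,\cF)\otimes_AN .
\]
It suffices to show that $-\otimes_AN$ is $t$-exact.

Since $\LL$ takes compact objects to coherent complexes, $H^0(A)$ and all $\Hom(P_\xi,P)$ are finite modules over $H^0(Y,\cO)$. Let $L$ be a simple right $H^0(A)$-module; it is finite-dimensional. The perverse sheaf $\cF={}^pH^0(L\otimes_AP)$ satisfies $\RHom(P,\cF)=L$. Its microstalks $L\otimes_{H^0(A)}\Hom(P_\xi,P)$ are finite-dimensional, so it is constructible. By Theorem~\ref{th:input}(3), $L\otimes_AN$ lies in degree zero, and hence so does its dual $N^\vee\otimes_AL^*$.

Nakayama's lemma, applied to the top cohomology, now shows that $N$ and $N^\vee$ are both connective. Thus $-\otimes_AN\simeq\RHom_A(N^\vee,-)$ is right and left $t$-exact.
\end{proof}

\subsection{The constant sheaf}

Write $\uC\in\cA(X)$ for the constant sheaf and $1\in Y$ for the trivial local system. We will use the following condition on a complex of vector spaces $E$:
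\begin{equation}\label{eq:star}
\text{for some $n$,}\quad H^{<n}(E)=0,\quad \dim H^n(E)=1,\quad H^{n+2}(E)=0 .
\end{equation}
Since $G$ is semisimple, it holds for $H^*(G^k)$ and for $H^*_G(G^k)$.

\begin{lemma}\label{l:const}
\begin{enumerate}
\item A function $f$ on $Y$ with $f(1)\ne0$ acts invertibly on $\uC$.
\item Let $E$ be an exact functor from $\cA(X)$ to complexes of vector spaces. If $E(H_{V,x}\uC)$ satisfies \eqref{eq:star}, then $\dim V=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex $H_V\uC$ is the pullback of $\RG(\Gr,\IC_V)$, viewed as a complex on the classifying stack of the connected group generated by arcs in $G$ and changes of coordinate. For irreducible $V$, its cohomology lies in degrees of one parity, so it splits. Therefore
\begin{equation}\label{eq:HC}
H_V\uC\simeq H^*(\Gr,\IC_V)\otimes\uC\quad\text{on }\Bun_G(X)\times X .
\end{equation}

(1) On each component of $\Bun_G(X)$, functions on $Y$ act on $\uC$ by scalars, hence by evaluation at a semisimple local system $\sigma$. By \eqref{eq:HC}, the monodromy of $H_V\uC$ along $X$ is trivial. So $\mathrm{tr}(\sigma(\gamma),V)=\dim V$ for all $\gamma$ and $V$, and $\sigma=1$.

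(2) We have $E(H_{V,x}\uC)\simeq H^*(\Gr,\IC_V)\otimes E(\uC)$. By \cite{MV}, the first factor is $V$, graded by the weights of a principal $\mathrm{SL}_2$. If its lowest weight $-m$ were negative, the weight $-m+2$ would also occur, contradicting \eqref{eq:star}. So $V$ lies in degree zero, and \eqref{eq:star} gives $\dim V=1$.
\end{proof}

\section{Geometry of character stacks}

\subsection{Factoriality}

\begin{prop}\label{p:ufd}
Let $X$ have genus $g\ge3$. Then $R=\Hom(\pi_1(X,x),\dG)$ is an irreducible normal local complete intersection of codimension $d$ in $(\dG)^{2g}$. In particular, $\Loc(X)=R/\dG$ is classical and Gorenstein. For every $k\ge0$, each reflexive sheaf of rank one on $(R\times(\dG)^k)/\dG$ is trivial.
\end{prop}

\begin{proof}
We compare $R$ with $\Bun_{\dG}(X)$, as is done for the fundamental group in the fifth paper of \cite{GLC}. Put $b=(g-1)d=\dim\Bun_{\dG}(X)$.

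{\em Step 1.} We claim that the stack of pairs $(\cE,\alpha)$, with $\cE\in\Bun_{\dG}(X)$ and $0\ne\alpha\in H^0(X,\dg_\cE)$, has dimension at most $b-3$. The count follows \cite[\S2.10]{BD}.

Take the Jordan decomposition $\alpha=s+\nu$ in the Lie algebra of $\mathrm{Aut}(\cE)$. The section $s$ amounts to a reduction of $\cE$ to a Levi subgroup $L$ and an element of the center $\mathfrak z$ of $\frl$. At the generic point of $X$, the Jacobson--Morozov filtration of $\nu$ gives a reduction to a parabolic $P\subset L$, with Lie algebra $\frl_{\ge0}$. This reduction extends to $X$, and $\nu$ is a section of $(\frl_{\ge2})_\cE$.

Deformations of the pair consisting of the $P$-bundle and $\nu$ are governed by the two-term complex $[\nu,-]:(\frl_{\ge0})_\cE\to(\frl_{\ge2})_\cE$. This map is generically surjective, so there are no obstructions. Such pairs therefore form a smooth stack of dimension
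\[
(g-1)(\dim\frl_0+\dim\frl_1)-\deg(\frl_1)_\cE .
\]
The section $\nu$ gives a generic isomorphism from $(\frl_{-1})_\cE$ to its dual $(\frl_1)_\cE$, so the last degree is nonnegative. Let $o$ be the dimension of the $\dG$-orbit of a generic value of $\alpha$. Then $\dim\frl_0+\dim\frl_1=d-o$, while $o\ge2$ and $o\ge2\dim\mathfrak z$. So the pairs $(\cE,\alpha)$ of the given type have dimension at most $o/2+(g-1)(d-o)\le b-3$.

{\em Step 2.} Let $B_n\subset\Bun_{\dG}(X)$ be the locus where $h^0(\dg_\cE)=n$. Step 1 says that $\dim B_n+n\le b-3$ for $n>0$. The connections on $\cE\in B_n$, if any exist, form an affine space of dimension $b+n$, and they do exist when $n=0$.

Identify $R$ analytically with the space of framed connections \cite{Si}, and let $R^\circ$ be the preimage of $B_0$. Then $R^\circ/\dG$ is an affine space bundle over $B_0$. Hence $R^\circ$ is a connected manifold of dimension $2b+d=(2g-1)d$, and its complement has dimension at most $2b+d-3$. Since $R$ is locally cut out in $(\dG)^{2g}$ by $d$ equations, the first assertion follows from Serre's criterion.

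{\em Step 3.} Let $R^{sm}$ be the smooth locus. Since $\dG$ is $2$-connected, the codimension bounds give
\[
H^j(R^{sm},\ZZ)=H^j(R^\circ,\ZZ)=H^j(B_0,\ZZ)=H^j(\Bun_{\dG}(X),\ZZ),\qquad j\le2 .
\]
The stack $\Bun_{\dG}(X)$ has the homotopy type of $\mathrm{Map}(X,B\dG)$. Thus $H^1(R^{sm},\ZZ)=0$, and every class in $H^2(R^{sm},\ZZ)$ is the integral $\int_Xc$ of a characteristic class $c\in H^4(B\dG,\ZZ)$ of the universal local system.

Let $\mathcal L$ be an algebraic line bundle on $R^{sm}$, with $c_1(\mathcal L)=\int_Xc$. Fix a Zariski dense representation of the surface group of genus $g-1$ on the last $g-1$ handles. Letting the two monodromies of the first handle vary in a maximal torus $T^\vee$, we get a map $T^\vee\times T^\vee\to R^{sm}$. The pullback of $\int_Xc$ is, up to sign, the bilinear form associated with $c$, regarded as an element of $H^1(T^\vee)\otimes H^1(T^\vee)$. Algebraic line bundles on a torus are trivial, so $c=0$.

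Choose a smooth projective compactification of $R^{sm}$. Its first Betti number vanishes, and the kernel of restriction to $H^2(R^{sm},\ZZ)$ is spanned by boundary divisors. So $\mathcal L$ has an extension with zero Chern class, and this extension is trivial. We conclude that $R$ is factorial.

The product $R\times(\dG)^k$ is factorial as well, because the complement of the big cell in $\dG$ is a union of principal prime divisors. Finally, $\dG$ has no nonconstant invertible functions, so the trivial line bundle has only one equivariant structure.
\end{proof}

\subsection{Amplitude and codimension}

\begin{lemma}\label{l:CM}
Let $Y=\Loc(X)$ with $X$ of genus at least three, and let $i:Z\to Y$ be a closed substack of pure codimension $c$. Let $\cM\in\QCoh(Y)^{\le0}$ have coherent cohomology sheaves, all killed by the ideal of $Z$. Suppose that $\RHom(\cM,V\otimes\cO_Y)$ lies in degrees $\le c$ for every $V$. Then $\cM\simeq i_*\cK$, where $\cK$ is a maximal Cohen--Macaulay sheaf on $Z$, possibly zero.
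\end{lemma}

\begin{proof}
Let $\mathbb D=\mathrm R\mathcal{H}om(-,\cO_Y)$. As $Y$ is Gorenstein, $\mathbb D$ is an involution on complexes with coherent cohomology. It takes connective complexes supported on $Z$ to complexes in degrees $\ge c$. The hypothesis says that $\mathbb D\cM$ lies in degrees $\le c$, so $(\mathbb D\cM)[c]$ is a sheaf supported on $Z$. Applying $\mathbb D$ again, we see that $\cM$ lies in degrees $\ge0$. Thus $\cM$ is a sheaf whose dual lies in the single degree $c$.
\end{proof}

\subsection{Pinching correspondences}\label{ss:pinch}

Let $X$ be a surface with $k\ge0$ disjoint simple closed curves, whose complement $U$ is connected. Let $X_0$ be obtained by collapsing each curve to a point, and let $X'\to X_0$ be the surface obtained by separating the branches. We allow $k=0$, when this amounts to an identification of $X$ with $X'$. Assume that $X$ and $X'$ are admissible.

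Choose $x\in U$. The group $\Pi=\pi_1(U,x)$ maps to $\pi_1(X,x)$ and surjects onto $\pi_1(X',x)$. Abbreviate \eqref{eq:corr} as
\[
Y\xleftarrow{\ i\ }Z\xrightarrow{\ p\ }Y'=R'/\dG .
\]
The space $X_0$ is homotopy equivalent to the wedge of $X'$ with $k$ circles. Hence $Z=(R'\times(\dG)^k)/\dG$, the map $p$ is smooth, and $p^!\simeq p^*[kd]$. The map $i$ is a closed embedding of codimension $kd$, whose ideal is generated by the matrix entries of $\sigma(\gamma)-1$ for $\gamma\in\ker(\Pi\to\pi_1(X',x))$.

On spaces of singularities, $p$ induces an isomorphism and $i$ induces the inclusion $H^0(X,(\dg)^*_\sigma)\subset H^0(X',(\dg)^*_\sigma)$. By \cite[Prop.~7.1.3]{AG}, we therefore have an adjoint pair
\[
i_*p^*:\cB(X')\rightleftarrows\cB(X):p_*i^! ,
\]
and the left adjoint preserves compact objects.

\section{A recognition principle}

\subsection{Statement}

We keep the notation of Section~\ref{ss:pinch}. Call a functor $\Psi:\cA(X)\to\cA(X')$ {\em $\Pi$-linear} if there are isomorphisms $\Psi H_{V,x}\simeq H_{V,x}\Psi$ that are natural in $V$, compatible with tensor products, and equivariant for the monodromy action of $\Pi$. These compatibilities are required only up to homotopy.

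\begin{theorem}\label{th:rec}
Let $\Psi:\cA(X)\to\cA(X')$ be a functor such that:
\begin{enumerate}
\item[(a)] $\Psi$ preserves limits and colimits;
\item[(b)] $\Psi$ has perverse amplitude in $[0,kd]$;
\item[(c)] some stalk of $\Psi(\uC)$ satisfies \eqref{eq:star};
\item[(d)] $\Psi$ is $\Pi$-linear.
\end{enumerate}
Then $\LL_{X'}\circ\Psi\simeq p_*i^!\circ\LL_X$.
\end{theorem}

\subsection{Analysis of the kernel}

\begin{proof}[Proof of Theorem~\ref{th:rec}]
By (a), $\Psi$ has a left adjoint that preserves compact objects. Let $F:\cB(X')\to\cB(X)$ be the corresponding functor on the spectral side. We must show that $F\simeq i_*p^*$.

{\em Step 1: linearity.} Let $\cP$ be the category of equivariant vector bundles of the form $V\otimes\cO$ on the scheme $\Hom(\Pi,\dG)$. It acts on both $\cA(X)$ and $\cA(X')$. Functions on this scheme are generated by matrix coefficients. Hence, by reductivity, every morphism of $\cP$ is obtained from morphisms of $\Rep(\dG)$ and monodromy operators by taking tensor products, compositions and linear combinations. So the isomorphisms in (d) are natural for all morphisms of $\cP$. Passing to left adjoints, we obtain isomorphisms
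\begin{equation}\label{eq:lin}
F(V\otimes\cM)\simeq V\otimes F(\cM),\qquad\text{natural in }V\otimes\cO\in\cP .
\end{equation}

{\em Step 2: the kernel is a Cohen--Macaulay sheaf.} An element $\gamma\in\ker(\Pi\to\pi_1(X',x))$ acts trivially on $V\otimes\cO_{Y'}$, hence on $V\otimes F(\cO_{Y'})$ by \eqref{eq:lin}. So the ideal of $Z$ kills the cohomology sheaves of the coherent complex $F(\cO_{Y'})$.

By (b), the left adjoint of $\Psi$ is right $t$-exact, so $F(\cO_{Y'})$ is connective by Lemma~\ref{l:exact}. By the same lemma and the other half of (b),
\[
\RHom(F(\cO_{Y'}),V\otimes\cO_Y)=\RHom(W_{X'},\Psi H_{V,x}W_X)
\]
lies in degrees $\le kd$. Lemma~\ref{l:CM} gives $F(\cO_{Y'})\simeq i_*\cK$, with $\cK$ maximal Cohen--Macaulay on $Z$.

{\em Step 3: the kernel determines the functor.} We claim that, functorially in compact objects $\cM\in\cB(X')$,
\begin{equation}\label{eq:kernel}
F(\cM)\simeq i_*(\cK\otimes^{L}p^*\cM).
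\end{equation}
Since $\Pi$ surjects onto $\pi_1(X',x)$, every morphism between bundles $V\otimes\cO_{Y'}$ lifts to $\cP$. So \eqref{eq:lin} gives \eqref{eq:kernel} on the additive category of these bundles. No higher coherence is needed here, since both sides take values in the abelian category of sheaves. These bundles generate $\QCoh(Y')$ and have no higher Ext groups between them. It follows that $\bu F\,\Xi\simeq i_*(\cK\otimes^Lp^*(-))$ on all of $\QCoh(Y')$.

For compact $\cM$, let $D(\cM)$ be the cone of $\bu F(\Xi\bu\cM)\to\bu F(\cM)$. It is bounded above, it vanishes if $\cM$ is perfect, and $D(V\otimes\cM)\simeq V\otimes D(\cM)$. Let $\iota$ be the regular embedding of $Y'$ in the smooth stack $(\dG)^{2g'}/\dG$, where $g'$ is the genus of $X'$. Its conormal bundle is $(\dg)^*\otimes\cO$. The complex $\iota^*\iota_*\cM$ is perfect, and the fiber of $\iota^*\iota_*\cM\to\cM$ has a finite filtration with graded pieces $\bigwedge^j(\dg)^*\otimes\cM[j]$, $j\ge1$.

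Thus, if $D(\cM)$ lies in degrees $\le n$, then $H^nD(\cM)$ is a quotient of $H^nD(\iota^*\iota_*\cM)=0$. So $D(\cM)=0$. Since $\bu$ is fully faithful on coherent complexes, this proves \eqref{eq:kernel}.

{\em Step 4: the kernel is free at the trivial local system.} The product of commutators has zero differential at the identity. So the local ring of $R'\times(\dG)^k$ at $1$ is a complete intersection whose equations lie in the square of the maximal ideal. Bounded complexes of finite modules over it have support varieties, which are closed cones in $(\dg)^*$. These are the fibers at $1$ of the singular supports \cite[\S6]{AG}. By \cite[Thms.~5.6 and 6.1]{AB}, the derived tensor product of two finite modules is bounded if and only if their support varieties have no nonzero point in common. Passing to syzygies extends this to bounded complexes.

Start with the skyscraper sheaf at $1\in Y'$, whose support variety is all of $(\dg)^*$. Take successive cones of the cohomological operators given by homogeneous generators of $\mathrm{Sym}(\dg)^{\dG}$. The result is a coherent complex $\cM$ on $Y'$, supported at $1$, whose support variety is the nilpotent cone. It is compact in $\cB(X')$, so $\cK\otimes^Lp^*\cM$ is bounded by \eqref{eq:kernel}. As $p$ is smooth, $p^*\cM$ has the same support variety as $\cM$. Therefore the support variety of $\cK$ contains no nonzero nilpotent element.

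On the other hand, this variety is a closed $\dG$-stable cone. If it were nonzero, it would contain a line fixed by a Borel subgroup, and such a line is nilpotent. So $\cK$ has finite projective dimension at $1$. By the Auslander--Buchsbaum formula, it is free there.

{\em Step 5: the kernel is trivial.} Let $V\in\Rep(\dG)$ be the fiber of $\cK$ at $1$. By reductivity, there is a map $V\otimes\cO_Z\to\cK$ inducing the identity on this fiber, and by Step 4 it is an isomorphism near $1$. Invariant functions separate disjoint closed invariant subsets. So there is a function $f$ on $Y$, with $f(1)\ne0$, that vanishes on the support of the cone.

For compact $\cM$, the function $f$ acts nilpotently on the cone of the induced map $V\otimes i_*p^*\cM\to F(\cM)$. By Lemma~\ref{l:const}(1), this cone is left orthogonal to $\LL\uC$. By adjunction,
\[
\Psi(\uC)\simeq\LL^{-1}p_*i^!\LL(H_{V^*,x}\uC).
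\]
Condition (c) and Lemma~\ref{l:const}(2) now give $\dim V=1$. Since $Z$ is irreducible and normal, $\cK$ is reflexive of rank one. By Proposition~\ref{p:ufd}, $\cK\simeq\cO_Z$, and \eqref{eq:kernel} completes the proof.
\end{proof}

\section{Microlocal geometry of degenerations}

\subsection{Parallel transport}

For a family of curves $\pi:\cX\to S$, let $\Bun_\pi\to S$ be the stack of $G$-bundles on the fibers. It is smooth over $S$, also when the fibers are nodal.

\begin{theorem}[\cite{NYcone}, \cite{FK}]\label{th:family}
Let $\pi$ be a smooth projective family of connected curves of positive genus over a smooth variety $S$.
\begin{enumerate}
\item There is a closed conic algebraic Lagrangian $\cN_\pi\subset T^*\Bun_\pi$, non-characteristic over $S$, that maps bijectively onto the nilpotent cone of each fiber. It consists of the covectors killed by some Borel reduction.
\item If $\sing(\cF)\subset\cN_\pi$, then the singular support of $H_V\cF$ lies in the pullback of $\cN_\pi$ to $\Bun_\pi\times_S\cX$.
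\item After base change to a contractible analytic manifold, restriction to any fiber $X_s$ is an equivalence $\Sh_{\cN_\pi}(\Bun_\pi)\to\cA(X_s)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The conventions of \cite{FK} assume that the derived group is simply connected. Part (3) for our $G$ follows by descent. Choose a central extension $\wt G\to G$ by a torus $T_0$, such that $\wt G$ has simply connected derived group. The induced map of stacks of bundles is smooth and surjective, and the terms of its \v Cech nerve are the stacks of $\wt G\times T_0^n$-bundles. By the description in (1), their cones $\cN_\pi$ are pulled back from that of $G$. Now apply \cite{FK} to each term and take the limit.
\end{remark}

Let $h:X\to X'$ be an orientation-preserving diffeomorphism of admissible surfaces. A path in Teichm\"uller space realizes its isotopy class. Project this path to a fine moduli space of curves with level structure, and apply Theorem~\ref{th:family}(3) along it. We obtain an equivalence $T_h:\cA(X)\to\cA(X')$.

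\begin{prop}\label{p:transport}
The equivalence $\LL_{X'}T_h\LL_X^{-1}$ is isomorphic to the one induced by $h:\Loc(X)\simeq\Loc(X')$.
\end{prop}

\begin{proof}
Apply Theorem~\ref{th:rec} with $k=0$. Condition (a) is clear. Condition (b) holds because non-characteristic restriction is $t$-exact up to the shift by the codimension. Condition (c) holds because $T_h\uC\simeq\uC$. Restriction to a fiber commutes with Hecke functors, so Theorem~\ref{th:family}(2) gives (d).
\end{proof}

\subsection{Nearby cycles}

Return to the degeneration of Section~\ref{ss:intro pinch}. Assume that $X$ has genus at least three, but make no assumption on the genus of $X'$. Let $\Delta\subset S$ be a small coordinate disk about the singular value $0$. Let $\Delta_+$ be its open right half, and take $X$ to be a fiber over $\Delta_+$.

An object $\cF\in\cA(X)$ extends uniquely to a complex $\wt\cF$ over $\Delta_+$ with singular support in $\cN_\pi$. Writing $j:\Bun_\pi|_{\Delta_+}\to\Bun_\pi|_\Delta$ for the inclusion, we put
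\[
\psi\cF=(j_*\wt\cF)|_{\Bun_G(X_0)},
\]
and define $\Psi$ by \eqref{eq:Psi}. The cotangent vectors to $\Bun_G(X_0)$ at $\cE$ are the sections of $\frg^*_\cE\otimes\omega_{X_0}$, so it makes sense to ask whether they are nilpotent.

\begin{lemma}\label{l:psi}
The functor $\psi$ is $t$-exact, preserves limits and colimits, and takes $\uC$ to the constant sheaf. The singular support of $\psi\cF$ is nilpotent.
\end{lemma}

\begin{proof}
Work in a smooth chart $B\to\Bun_\pi$ of finite type, with special fiber $B_0$. Since $\cN_\pi$ is algebraic over $S\setminus\{0\}$, all the complexes $\wt\cF$ are weakly constructible for one algebraic Whitney stratification of $B$. Hence all the complexes $j_*\wt\cF$ are weakly constructible for one subanalytic stratification. A stalk of $\psi\cF$ is the cohomology of $\wt\cF$ on a compact Milnor fiber that does not depend on $\cF$. This is a fixed finite limit of stalks, so $\psi$ preserves limits and colimits. Since $B\to S$ is smooth, $\psi\uC$ is constant.

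Suppose $\cF$ is perverse. Extend it over the universal cover of $\Delta\setminus\{0\}$, and take the direct image with proper supports to $B|_\Delta$. After the shift by $[1]$, this is a weakly constructible perverse sheaf. Its nearby cycles contain $\psi\cF[1]$ as a direct summand. So $\psi\cF$ is perverse by \cite[Cor.~10.3.13]{KS}.

Finally, write $B$ locally as $B_0\times\Delta$. By the estimates \cite[Thm.~6.3.1, Cor.~6.4.4]{KS} for $j_*$ and for restriction, each covector in $\sing(\psi\cF)$ is a limit of $B_0$-components of covectors in $\sing(\wt\cF)$. These components are nilpotent Higgs fields on smooth fibers. Nilpotent Higgs fields form a closed subset of the relative cotangent bundle over all of $\Delta$, namely the zero locus of the relative Hitchin map. So the limit is nilpotent.
\end{proof}

\begin{prop}\label{p:Psi}
The functor $\Psi$ takes values in $\cA(X')$ and satisfies conditions \textup{(a)--(d)} of Theorem~\ref{th:rec}.
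\end{prop}

\begin{proof}
Let $B'\to\Bun_G(X')$ be a chart over which the universal bundle is trivialized at the $2k$ preimages of the nodes. Over this chart, $q$ is the projection $B'\times G^k\to B'$, where $G^k$ records the gluing at the nodes. The component of a Higgs field along $G^k$ is given by its residues. So, by Lemma~\ref{l:psi}, this component is nilpotent on $\sing(\psi\cF)$.

Let $G_c\subset G$ be a maximal compact subgroup. Let $\rho:G^k\to\mathbb R$ be the squared distance to the base point in the symmetric space $(G/G_c)^k$. This function is smooth and proper, and has no critical points where $\rho>0$. Its differential annihilates the Lie algebra of $G_c^k$, and so is semisimple. A nonzero semisimple element is not nilpotent. Hence, where $\rho>0$, no covector in $\sing(\psi\cF)$ has component $d\rho$ along $G^k$.

By \cite[Prop.~5.4.17]{KS}, the direct image $q_*\psi\cF$ is therefore computed on $B'\times\{\rho\le1\}$, which is proper over $B'$, and it satisfies the usual singular support estimate for a proper map. A Higgs field on $X'$ is nilpotent if the induced Higgs field on $X_0$ is. Thus $\Psi\cF\in\cA(X')$.

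Properness also shows that $\Psi$ preserves colimits. It preserves limits because $\psi$ and $q_*$ do. This proves (a). The map $q$ is smooth and affine of relative dimension $kd$. So $q_*$ has perverse amplitude in $[-kd,0]$, by adjunction and by Artin vanishing \cite[Prop.~10.3.17]{KS}. This proves (b). The stalks of $\Psi\uC$ are $H^*(G^k)[-kd]$, which proves (c).

For (d), delete small neighborhoods of the nodes from $\cX|_\Delta$, and trivialize the remaining family as $U\times\Delta$. Modification at the variable point of $U$ defines monoidal actions of $\Rep(\dG)$ on the categories of all sheaves on
\[
\Bun_\pi|_{\Delta_+}\times U,\quad \Bun_\pi|_{\Delta}\times U,\quad \Bun_G(X_0)\times U,\quad \Bun_G(X')\times U .
\]
The Hecke correspondences over these stacks are related by base change. So $j^*$, $q^*$ and restriction to the special fiber are module functors. Since $\Rep(\dG)$ is rigid, so are the right adjoints $j_*$ and $q_*$.

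On complexes that are locally pulled back along the projection forgetting $U$, these functors are computed pointwise in $U$, and so respect monodromy. By Theorem~\ref{th:family}(2), the complex $H_V\wt\cF$ is of this kind, and its restriction to $x\in U$ is the extension of $H_{V,x}\cF$. Applying the composite module functor to the pullback of $\wt\cF$, and restricting to $x$, gives the isomorphisms required in (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:nodal}]
Combine Proposition~\ref{p:Psi} with Theorem~\ref{th:rec}, taking the curves of Section~\ref{ss:pinch} to be the vanishing cycles. The proof that $\Psi$ lands in $\cA(X')$ made no use of the genus of $X$.
\end{proof}

\section{Three-manifolds}

\subsection{Cobordisms}\label{ss:cob}

Let $C$ be a cobordism between admissible surfaces, made of $k$ $2$-handles. The attaching curves have connected complement. On surfaces of a given genus, any two such systems of $k$ curves are related by an orientation-preserving diffeomorphism. Moreover, every irreducible nodal curve has an algebraic smoothing.

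So we may choose a degeneration with $k$ nodes, and identify $C$ with the cobordism obtained by attaching $2$-handles along its vanishing cycles. Let $h$ and $h'$ be the resulting identifications at the two ends. We define
\[
\cA(C)=T_{h'}\circ\Psi\circ T_h .
\]
For the reversed cobordism $\overline C$, which is made of $k$ $1$-handles, we let $\cA(\overline C)$ be the left adjoint of $\cA(C)$, shifted by $[kd]$.

A connected cobordism $M$ between admissible surfaces has a handle decomposition consisting of $1$-handles followed by $2$-handles. The middle surface is connected of genus at least three. So decompositions as in Section~\ref{ss:intro cob} exist, and each defines a functor $\cA(M)$.

\begin{proof}[Proof of Theorem~\ref{th:cob}]
Collapsing the cocores of the handles gives a homotopy equivalence $C\simeq X_0$, compatible with the maps from both ends. So the case $M=C$ follows from Theorem~\ref{th:nodal} and Proposition~\ref{p:transport}. Passing to left adjoints, we see that $\cA(\overline C)$ corresponds to $i_*p^*[kd]\simeq i_*p^!$. This is the case $M=\overline C$.

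If $M=M_1\cup_XM_2$, then $\Loc(M)$ is the derived fiber product $\Loc(M_1)\times_{\Loc(X)}\Loc(M_2)$. By base change for ind-coherent sheaves \cite{GRoz}, the functor $t_*s^!$ of $M$ is the composite of those of $M_1$ and $M_2$. The theorem follows.
\end{proof}

An irreducible local system $\sigma:\mathrm{pt}\to\Loc(X)$ has a Hecke eigensheaf $\cF_\sigma=\LL^{-1}(\sigma_*\CC)$.

\begin{cor}\label{cor:framed}
Let $M$ be a closed connected oriented three-manifold, $X$ an admissible surface, and $N=M\,\#\,(X\times[0,1])$. For every irreducible $\sigma$, the Whittaker coefficient $\RHom(W_X,\cA(N)\cF_\sigma)$ is isomorphic to the complex of functions on the derived scheme of framed $\dG$-local systems on the punctured manifold $M\setminus\mathrm{pt}$. Its zeroth cohomology is $\cO(\Hom(\pi_1(M),\dG))$.
\end{cor}

This complex computes the representation homology of $M\setminus\mathrm{pt}$ in the sense of \cite{BRY}.

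\begin{proof}
By Theorem~\ref{th:cob} and base change, the Whittaker coefficient is $\RG(s^{-1}(\sigma),\omega)$. Relative to its incoming boundary, $N$ is homotopy equivalent to $X\vee(M\setminus\mathrm{pt})$. So $s^{-1}(\sigma)$ is the derived scheme in the statement. A Heegaard diagram presents it as a fiber of a map $(\dG)^n\to(\dG)^n$, whence $\omega\simeq\cO$.
\end{proof}

\subsection{Handlebodies}

Let $X$ have genus $g\ge3$, and put $c=(g-1)d$. For a handlebody $H$ bounded by $X$, the stack $Z=\Loc(H)=(\dG)^g/\dG$ is smooth, with $\omega_Z\simeq\cO_Z[c]$. The restriction map $i:Z\to Y=\Loc(X)$ is a closed embedding of codimension $c$.

\begin{prop}\label{p:handlebody}
The object $\cS_H$ exists, and $\LL(\cS_H)\simeq\br(i_*\omega_Z)$.
\end{prop}

\begin{proof}
By Proposition~\ref{p:transport}, we may assume that $X$ is the nearby fiber of a degeneration with $g$ nodes, whose vanishing cycles are the meridians of $H$. Let $BG\subset\Bun_G(\PP^1)$ be the open substack of trivial bundles. Put
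\[
\Psi_0(\cF)=\Psi(\cF)|_{BG}[d],\qquad \Phi(\cF)=\RG(BG,\Psi_0\cF).
\]
By Proposition~\ref{p:Psi}, $\Psi_0$ preserves limits and colimits, and has amplitude in $[0,gd]$ for the perverse $t$-structure on the source and the ordinary one on the target. So its left adjoint is right $t$-exact and preserves compact objects. Applying this adjoint to the constant sheaf gives an object $Q\in\cA(X)^{\le0}$ corepresenting $\Phi$. By \eqref{eq:SH}, $\cS_H=Q[c]$.

We follow the proof of Theorem~\ref{th:rec}, with extra care because $Q$ need not be compact.

{\em Step 1: finiteness and support.} Complexes on $BG$ are modules over the algebra of chains $C_*(G)$. The trivial module has a resolution by finite free modules. So, for each $n$, there is a compact object mapping to $Q$ with cone in $\cA(X)^{\le-n}$. By Lemma~\ref{l:exact}, $\overline Q=\bu\LL Q$ is connective with coherent cohomology sheaves.

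The vanishing cycles are contractible in $\PP^1$. By $\Pi$-linearity they act trivially on $\Phi H_{V,x}$, hence on $H_{V^*,x}Q$. So the ideal of $Z$ kills the cohomology sheaves of $\overline Q$.

{\em Step 2: amplitude.} We claim that $\Phi(\cF)$ lies in degrees $\le c$ for compact $\cF\in\cA(X)^{\le0}$.

Let $a_1,\dots,a_r$ be polynomial generators of $H^*(BG)$, of degrees $2m_1,\dots,2m_r$. Then $\sum(2m_l-1)=d$. On $BG$, form the complexes
\[
K_l=\Cone(a_1)\otimes\dots\otimes\Cone(a_l),\qquad a_l:\CC_{BG}[-2m_l]\to\CC_{BG}.
\]
The last one, $K_r$, is the direct image of $\CC$ along $\mathrm{pt}\to BG$. Restriction of bundles to a section through $x$ gives a map $\ev$ to $BG$ from each of our stacks of bundles. Put $\cF_l=\cF\otimes\ev^*K_l$. The projection formula gives $\Psi_0(\cF_l)\simeq\Psi_0(\cF)\otimes K_l$. Consequently, for any $\cF\in\cA(X)$,
\begin{equation}\label{eq:stalk}
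\Phi(\cF\otimes\ev^*K_r)\ \text{ is the stalk of }\ \Psi_0(\cF).
\end{equation}
In our case this stalk lies in degrees $\le gd$.

Each $\cF_{l-1}$ is compact. The class $a_l$ acts by zero on its stalks, so the colimit of $\cF_{l-1}\to\cF_{l-1}[2m_l]\to\cdots$ vanishes. By compactness, $a_l$ acts nilpotently on $\cF_{l-1}$.

Suppose $\Phi(\cF_l)$ lies in degrees $\le n$. By the long exact sequence, $a_l$ is injective on $H^j\Phi(\cF_{l-1})$ for all $j>n-(2m_l-1)$. By nilpotence, these groups vanish. Descending from $l=r$, we find that $\Phi(\cF)$ lies in degrees $\le gd-d=c$, as claimed.

By \eqref{eq:bdd}, $\RHom(\overline Q,V\otimes\cO_Y)=\Phi(H_{V,x}W_X)$, and the claim applies by Lemma~\ref{l:exact}. Lemma~\ref{l:CM} gives $\overline Q\simeq i_*\cK$ with $\cK$ maximal Cohen--Macaulay. Since $Z$ is smooth, $\cK$ is a vector bundle.

{\em Step 3: lifting to $\cB(X)$.} By \eqref{eq:bdd}, we get a map $\LL Q\to\br(i_*\cK)$, whose cone $D$ is killed by $\bu$. Let $\mathcal R\subset\cB(X)$ be the right orthogonal of the kernel of $\bu$. By \eqref{eq:bdd} again, $\mathcal R$ contains $\br(i_*\cK)$ and all compact objects.

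Let $\Theta$ be the endofunctor of $\cB(X)$ corresponding to $-\otimes\ev^*K_r$. It is conservative, as one sees on stalks. It preserves $\mathcal R$, being an iterated cone of shifts of the identity. Since $K_r$ is self-dual up to shift, \eqref{eq:stalk} shows that $\Theta\LL Q$ is compact. Thus $\Theta D$ lies both in $\mathcal R$ and in the kernel of $\bu$. So $\Theta D=0$, and $\LL Q\simeq\br(i_*\cK)$.

{\em Step 4: the rank.} Let $V$ be the fiber of $\cK$ at $1$. As in Step 5 of the proof of Theorem~\ref{th:rec}, there is a map $V\otimes\cO_Z\to\cK$ whose cone is killed by a function that does not vanish at $1$. Lemma~\ref{l:const}(1) gives
\[
\Phi(\uC)\simeq\RHom(\br(i_*\cO_Z),\LL H_{V^*,x}\uC).
\]
The left side is $H^*_G(G^g)[-c]$, which satisfies \eqref{eq:star}. So $\cK$ is a line bundle by Lemma~\ref{l:const}(2). Since $\dG$ is semisimple and simply connected, line bundles on $(\dG)^g/\dG$ are trivial. Hence $\LL\cS_H\simeq\br(i_*\cO_Z)[c]\simeq\br(i_*\omega_Z)$.
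\end{proof}

\subsection{The correspondence}

\begin{proof}[Proof of Theorem~\ref{th:closed}]
(1) Write $M=H\cup_XC$, with $C$ made of $2$-handles. By Theorem~\ref{th:cob}, $\cA(C)$ corresponds to the functor $p_*i^!$ of Section~\ref{ss:pinch}. This functor commutes with $\br$, because its left adjoint preserves nilpotent singular support. By base change, it takes the direct image of $\omega_{\Loc(H)}$ to the direct image of $\omega_{\Loc(M)}$. Now apply Proposition~\ref{p:handlebody}.

(2) Let $M=H_1\cup_XH_2$, and let $i_n:Z_n=\Loc(H_n)\to\Loc(X)$ be the two embeddings. Use Proposition~\ref{p:handlebody}, the definition of $\br$, and then \eqref{eq:bdd} together with $\bu\br\simeq\bu$. We obtain
\begin{align*}
\cA(M)&\simeq\RHom(\br\, i_{2*}\cO_{Z_2},\br\, i_{1*}\omega_{Z_1})\simeq\RHom(\br\, i_{2*}\cO_{Z_2},i_{1*}\omega_{Z_1})\\
&\simeq\RHom(i_{2*}\cO_{Z_2},i_{1*}\omega_{Z_1})\simeq\RG(Z_2,i_2^!i_{1*}\omega_{Z_1}).
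\end{align*}
Since $\Loc(M)=Z_1\times_{\Loc(X)}Z_2$, base change identifies the last complex with $\RG(\Loc(M),\omega_{\Loc(M)})$. Each of these isomorphisms is linear over functions on $\Loc(X)$, which gives the assertion about excursion operators.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} D. Arinkin and D. Gaitsgory,
Singular support of coherent sheaves and the geometric Langlands conjecture,
Selecta Math. (N.S.) 21 (2015), 1--199.

\bibitem{AB} L. Avramov and R.-O. Buchweitz,
Support varieties and cohomology over complete intersections,
Invent. Math. 142 (2000), 285--318.

\bibitem{BS} D. Baraglia and L. Schaposnik,
Higgs bundles and $(A,B,A)$-branes,
Comm. Math. Phys. 331 (2014), 1271--1300.

\bibitem{BD} A. Beilinson and V. Drinfeld,
Quantization of Hitchin's integrable system and Hecke eigensheaves, preprint.

\bibitem{BN} D. Ben-Zvi and D. Nadler,
Betti Geometric Langlands, arXiv:1606.08523.

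\bibitem{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh,
Relative Langlands duality, arXiv:2409.04677.

\bibitem{BRY} Yu. Berest, A. Ramadoss and W.-K. Yeung,
Representation homology of topological spaces,
Int. Math. Res. Not. (2022).

\bibitem{CG} F. Calegari and D. Geraghty,
Modularity lifting beyond the Taylor--Wiles method,
Invent. Math. 211 (2018), 297--433.

\bibitem{FK} J. F\ae rgeman and M. Kj\ae rsgaard,
Local constancy of the Betti automorphic category over the moduli of curves, arXiv:2610.12384.

\bibitem{FR} J. F\ae rgeman and S. Raskin,
Non-vanishing of geometric Whittaker coefficients for reductive groups, arXiv:2207.02955.

\bibitem{GLC} D. Gaitsgory and S. Raskin, with D. Arinkin, D. Beraldo, J. Campbell, L. Chen, J. F\ae rgeman, K. Lin and N. Rozenblyum,
Proof of the geometric Langlands conjecture I--V,
arXiv:2405.03599, 2405.03648, 2409.07051, 2409.08670, 2409.09856.

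\bibitem{GR} D. Gaitsgory and S. Raskin,
Geometric Langlands in positive characteristic from characteristic zero, arXiv:2508.02237.

\bibitem{GRoz} D. Gaitsgory and N. Rozenblyum,
A study in derived algebraic geometry, Vol. I,
Math. Surveys and Monographs 221, Amer. Math. Soc., 2017.

\bibitem{J} D. Jordan,
Langlands duality for skein modules of 3-manifolds, arXiv:2302.14734.

\bibitem{KW} A. Kapustin and E. Witten,
Electric-magnetic duality and the geometric Langlands program,
Commun. Number Theory Phys. 1 (2007), 1--236.

\bibitem{KS} M. Kashiwara and P. Schapira,
Sheaves on Manifolds,
Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem{MV} I. Mirkovi\'c and K. Vilonen,
Geometric Langlands duality and representations of algebraic groups over commutative rings,
Ann. of Math. (2) 166 (2007), 95--143.

\bibitem{NY} D. Nadler and Z. Yun,
Spectral action in Betti Geometric Langlands, arXiv:1611.04078.

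\bibitem{NYglue} D. Nadler and Z. Yun,
Automorphic gluing functor in Betti Geometric Langlands, arXiv:2105.12318.

\bibitem{NYcone} D. Nadler and Z. Yun,
The global nilpotent cone for universal curves, arXiv:2603.01261.

\bibitem{Si} C. Simpson,
Moduli of representations of the fundamental group of a smooth projective variety II,
Publ. Math. IH\'ES 80 (1994), 5--79.

\bibitem{WW} K. Wehrheim and C. Woodward,
Floer field theory for coprime rank and degree,
Indiana Univ. Math. J. 69 (2020).

\end{thebibliography}
\end{document}
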